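\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumerate}
\usepackage[round]{natbib}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\Ex}{\mathbf E}
\newcommand{\MI}{\mathrm I}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pad}{pad}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title{\bf The Optimal Error Exponent in Differentially Private\\ Graph Distance Release}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

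\begin{abstract}
\noindent How accurately can all pairwise shortest path (APSP) distances of a public $n$-vertex graph be released when its edge weights are private? The best known additive errors on general graphs are $\tilde O(n^{1/3})$ under approximate differential privacy (DP) and $\tilde O(n^{1/2})$ under pure DP. The best lower bound is $\tilde\Omega(n^{1/4})$.

\medskip\noindent We close both gaps for polynomially bounded weights, when neighboring inputs differ on one edge by at most one. For integer weights this is exactly the $\ell_1$ neighbor relation of \citet{Sea}. On every undirected graph, a pure DP mechanism releases synthetic weights that preserve all distances up to error $n^{1/4+o(1)}$. The main step is a compression theorem: after $R$ unit changes to the weights, the new distances can be described to this accuracy with $o(R)$ bits. The mechanism takes exponential time.

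\medskip\noindent For graphs with feedback vertex set number $\tau$, the error improves to $(\tau+1)^{1/4}n^{o(1)}$, and this exponent is optimal as well.
\end{abstract}

\section{Introduction}

Travel times in a road network are computed from the movements of individuals, and publishing them can reveal those movements. Differential privacy limits this leakage by requiring that one person have little effect on the distribution of the output. We ask how much accuracy this requirement costs for shortest path distances.

\head{Weight private graphs.} In the model of \citet{Sea}, the graph is public and its edge weights are private. Two neighbor relations are in use. Under \emph{single-edge} adjacency \citep{Din,FLZ}, one weight changes by at most one. Under Sealfon's \emph{$\ell_1$} adjacency, a total change of one may be spread over many edges. The two coincide for integer weights, such as traffic counts. We use single-edge adjacency and allow real weights.

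\subsection{Open Problem, and Previous Results}

Adding noise to each weight gives error $\tilde O(n)$ \citep{Sea}. By adding shortcuts between sampled vertices, \citet{FLL} and \citet{Che} obtained $\tilde O(n^{1/2})$. \citet{FLZ} recently reached $n^{1/3+o(1)}$, and they report that Chengyuan Deng did so independently. \citet{TE} sharpened this bound and improved the one for pure DP. In the other direction, \citet{Bod} proved a lower bound of $\tilde\Omega(n^{1/4})$. Table~\ref{tab} lists these results.\footnote{An $\tilde O(n^{1/4})$ upper bound was announced by \citet{Cam}. The later papers treat the problem as open, and we do not rely on that preprint.}

\begin{table}[h]
\centering\small
\begin{tabular}{lccccc}
\toprule
 & pure DP & approx.\ DP & adjacency & weights & time\\
\midrule
\citet{Sea} & $n$ & $n$ & $\ell_1$ & any & poly.\\
\citet{FLL} & -- & $n^{1/2}$ & $\ell_1$ & any & poly.\\
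\citet{Che} & $n^{2/3}$ & $n^{1/2}$ & $\ell_1$ & any & poly.\\
\citet{FLZ} & -- & $n^{1/3}$ & single edge & any & poly.\\
\citet{TE} & $n^{1/2}$ & $n^{1/3}$ & $\ell_1$ & any & poly.\\
This paper & $n^{1/4}$ & $n^{1/4}$ & single edge & $\le n^{O(1)}$ & exp.\\
\midrule
Lower bound \citep{Bod} & $n^{1/4}$ & $n^{1/4}$ & single edge & $\le n^{2}$ & any\\
\bottomrule
\end{tabular}
\caption{Additive error on general graphs for fixed $\epsilon$, up to factors $n^{o(1)}$. The weight bound in the last row is checked in Section~\ref{sec:lower}.}\label{tab}
\end{table}

The exponent $1/4$ is known to be attainable when the shortest paths are public \citep{Den,Ash}, and under approximate DP on planar graphs \citep{FLZ,TE}. The open problem is whether private routes make general graphs polynomially harder.

\subsection{Our Results and Techniques}

\head{The optimal exponent for general graphs.} Theorem~\ref{thm:main} gives error $n^{1/4+o(1)}$ under pure DP on every undirected graph with weights at most $n^{O(1)}$.

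We first reduce privacy to compression. It suffices to describe the distances approximately with $o(R)$ bits after $R$ unit changes to known weights. Shortcuts handle the paths that contain much more than $\sqrt n$ uncertain links. For a path with $h$ such links we then need error about $\sqrt h$.

If the changes were independent, concentration of measure would give this error with almost no description. For dependent changes, we partition the graph into clusters and announce local values whenever concentration fails. Each announcement is paid for by redundancy between the clusters. Redundancy also shortens the joint description of the clusters, so it cannot be charged twice. We therefore keep a nested sequence of descriptions, whose entropies decrease geometrically while their errors grow by a polylogarithmic factor at each step. The method works because an announcement costs only $(\ln\ln n)^{O(1)}$ times the redundancy that it exposes.

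\head{Graph with small feedback vertex set number.} If deleting $\tau\ge1$ vertices leaves a forest, \citet{FLL} obtain error $\tilde O(\tau)$. Theorem~\ref{thm:fvs} gives $\tau^{1/4}n^{o(1)}$ in our setting.

\subsection{More Related Work}

\begin{itemize}
\item \textbf{Private query release.} Packing numbers are the standard source of lower bounds for pure DP \citep{HT}. Lemma~\ref{lem:mech} is a converse, and it produces an exponential mechanism \citep{MT}. Lemma~\ref{lem:guide} uses multiplicative updates in the manner of \citet{HR}.
\item \textbf{Removing correlation.} Conditioning on a little information to make a distribution resemble a product is a known technique \citep{RT,Aus,Eld}. We need a version for shortest paths whose cost is nearly proportional to the total correlation.
\item \textbf{Metric tools.} We use the random partitions of \citet{CKR} and the exponential shifts of \citet{MPX}. Our shortcuts are those of \citet{FLL} and \citet{Che}, used for compression.
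\end{itemize}

\section{Background}

Let $G=(\V,\E)$ be a connected simple undirected graph with $n$ vertices and weights $w\in[0,n^{c_0}]^{\E}$, where $c_0\ge1$ is a fixed integer. Write $d_w$ for the shortest path distance, and
\[
\err(w,w')=\max_{u,v}|d_w(u,v)-d_{w'}(u,v)|.
\]

\subsection{Differential Privacy (DP)}

\begin{definition}[Neighboring]
Two weight vectors are neighbors if they differ on only one edge, and by at most one. In that case $\err(w,w')\le1$.
\end{definition}

\begin{definition}[Differential Privacy]
A randomized algorithm $\mathcal A$ is $(\epsilon,\delta)$-DP if $\Pr[\mathcal A(w)\in O]\le e^\epsilon\Pr[\mathcal A(w')\in O]+\delta$ for all neighbors $w,w'$ and all events $O$. It is $\epsilon$-DP, or pure, if $\delta=0$.
\end{definition}

\subsection{Basic Probability and Graph Facts}

Entropy $H$ and mutual information $\MI$ are in nats. The \emph{total correlation} of $X=(X_1,X_2,\dots)$ is $\TC(X)=\sum_aH(X_a)-H(X)$. It equals the relative entropy of $X$ with respect to the product of its marginals. We use the variational inequality
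\begin{equation}\label{eq:dv}
\Ex_\mu[\phi]\le\KL(\mu\|\nu)+\ln\Ex_\nu[e^\phi].
\end{equation}
The next lemma is the usual consequence of the convex distance inequality.

\begin{lemma}[\citealp{Tal}]\label{lem:tal}
Let $f$ be a function on a finite product probability space. Suppose that for each $x$ there is a vector $b\ge0$ with $\|b\|_2\le T$ such that $f(y)\le f(x)+\sum_{a:x_a\ne y_a}b_a$ for all $y$. Then $f$ differs from its median by more than $\lambda T$ with probability at most $4e^{-\lambda^2/4}$.
\end{lemma}

\begin{lemma}[\citealp{CKR}; \citealp{MN}]\label{lem:ckr}
For $s>0$, every finite metric space has a random partition into parts of diameter at most $s$ with the following property. For $0<y\le s/8$, the closed ball $B(x,y)$ meets more than one part with probability at most $\frac{16y}{s}\ln\frac{|B(x,s)|}{|B(x,s/8)|}$.
\end{lemma}

We also need two combinatorial facts. If each of $N$ sets has at least a fraction $p$ of some total mass, then the greedy algorithm finds a hitting set of size at most $(1+\ln N)/p$. Every pseudometric on $N$ points has a spanner with stretch $2q-1$ and $O(N^{1+1/q})$ edges \citep{Alt}.

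\section{Private Synthetic Graph Release for APSP Distance}

Fix an integer $q\ge10$, let $n$ be sufficiently large in terms of $c_0$ and $q$, and let $e^{-\sqrt{\ln n}}\le\epsilon\le1$. Put
\[
K=\lceil\epsilon^{-1}\ln^4n\rceil=n^{o(1)},\qquad\kappa=20Kn^{1/q},\qquad c=2q.
\]
Hidden constants may depend on $c_0$ and $q$, except in the exponents $O(c_0/q)$, $O(1/q)$ and $O(q^3)$, where they are absolute.

\subsection{Challenges and the New Algorithm}

Independent noise on a fixed path with $h$ edges has size about $\sqrt h$. A shortest path in a noisy graph, however, is chosen to exploit the noise, and its bias can be of order $h$. Our proof recovers the square root by working with descriptions of the distances in place of noisy weights.

Let $\Omega=\{0,1/n,2/n,\dots,n^{c_0}\}^{\E}$. The algorithm is as follows.
\begin{enumerate}[1)]
\item Round each weight down to a multiple of $1/n$, obtaining $w\in\Omega$.
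\item From $G$ and $\epsilon$ alone, solve the following linear program. Its variables are distributions $p(\cdot|x)$ on $\Omega$, one for each $x\in\Omega$. It minimizes $\max_x\sum_yp(y|x)\err(x,y)$, subject to $p(y|x)\le e^\epsilon p(y|x')$ for all $y$ and all neighbors $x,x'$.
\item Sample $\hat w$ from $p(\cdot|w)$ and publish the graph $G$ with weights $\hat w$.
\end{enumerate}
The running time is $\exp(\tilde O(|\E|))$. All the work lies in bounding the value of the linear program.

\subsection{Privacy Analysis}

Rounding maps neighbors to neighbors, so the constraints in step 2) make the algorithm $\epsilon$-DP. We now bound what these constraints cost. The number of neighbor steps between $w,w'\in\Omega$ is $\dist(w,w')=\sum_e\lceil|w_e-w'_e|\rceil$. Balls in $\Omega$ refer to this metric, whose diameter is less than $n^{c_0+2}$.

\begin{lemma}\label{lem:mech}
Let $\epsilon'=4^{-q-2}\epsilon$. Suppose that for every $R$, every ball of radius $R$ can be partitioned into at most $e^{\epsilon'R}$ sets of $\err$-diameter at most $\alpha$. Then the linear program has value $O(n^{3/q}\alpha+\epsilon^{-1}\ln n)$.
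\end{lemma}
\begin{proof}
Put $T=\lceil(\ln|\Omega|)^{1/q}\rceil=O(n^{3/q})$, $R_0=(c_0+2)(\ln n)/\epsilon'$, $\alpha^*=qT\alpha+R_0$ and $\theta_j=4^{-j}\epsilon/2$. Call $\psi:\Omega\to(0,\infty)$ \emph{smooth} if $\ln\psi$ changes by at most $\theta_0$ between neighbors. We will show that for every distribution $\mu$ on $\Omega$ there are $y\in\Omega$ and a smooth $\psi$ with
\begin{equation}\label{eq:dual}
\sum_w\mu(w)\psi(w)\big(\err(w,y)-\alpha^*\big)\le0.
\end{equation}
This suffices. Smooth functions with maximum one form a compact set. So the minimax theorem gives a finite mixture of pairs $(y_l,\psi_l)$, with weights $\nu_l$, such that $\sum_l\nu_l\psi_l(w)(\err(w,y_l)-\alpha^*)\le0$ for every $w$. Output $y_l$ with probability proportional to $\nu_l\psi_l(w)$. This is $2\theta_0$-DP and has expected error at most $\alpha^*$.

Suppose that \eqref{eq:dual} has no solution for some $\mu$. By compactness we may assume that $\mu$ has full support. We prove the following statement for $j=0,\dots,q$.
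\begin{quote}
$(*_j)$ Let $a,y$ be random elements of $\Omega$ with $a\sim\mu$ and $\err(a,y)\le(q-j)T\alpha$ always. Then there are a number $R\ge T^jR_0$ and a random $w$, coupled with $(a,y)$, such that $\Ex\dist(a,w)\le R$ and $\MI(w;y)\le\MI(a;y)-\theta_jR$.
\end{quote}
For $j=0$, choose the coupling, for each value of $y$, to minimize $\KL(Q_y\|\mu)+\theta_0\Ex[\dist(a,w)\mid y]$, where $Q_y$ is the law of $w$ given $y$. Moving a little mass of $Q_y$ to a neighbor cannot decrease this objective, so $Q_y/\mu$ is smooth. Since \eqref{eq:dual} fails, $\Ex[\err(w,y)\mid y]>\alpha^*$. Hence $R=\Ex\dist(a,w)\ge R_0$. Comparing with the choice $w=a$ gives $\MI(w;y)\le\Ex\KL(Q_y\|\mu)\le\MI(a;y)-\theta_0R$.

For the inductive step, take $w$ and $R$ from $(*_j)$. Let the label $\ell$ record $\dist(a,w)$ and the part containing $a$ in the ball of that radius around $w$. Then $H(\ell\mid w)\le\epsilon'R_0+\epsilon'R\le\theta_jR/2$. Draw $a'$ afresh from the law of $a$ given $(w,\ell)$. We have $a'\sim\mu$, $\err(a,a')\le\alpha$, $\Ex\dist(a,a')\le2R$, and
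\[
\MI(a';y)\le\MI(w;y)+H(\ell\mid w)\le\MI(a;y)-\theta_jR/2.
\]
Under the hypothesis of $(*_{j+1})$ this replacement can be made $T$ times in a row. Adding up the distances and the losses of information proves $(*_{j+1})$.

Finally, $(*_q)$ with $y=a$ gives $\ln|\Omega|\ge\theta_qT^qR_0>T^q$, a contradiction.
\end{proof}

\subsection{Fourth-Root Bound on the Approximation Error}

We start with a coarse description of the metric.

\begin{definition}[Guide and link length]
A \emph{guide} for $w$ is a metric $\rho$ on $\V$ with $d_w\le\rho\le c(d_w+\kappa)$. A pair $(x,y)$ is a \emph{link} if $\rho(x,y)\le d_w(x,y)+\kappa$. The \emph{link length} of $(u,v)$ is the least number of links in a chain from $u$ to $v$ whose $d_w$-lengths sum to $d_w(u,v)$.
\end{definition}

For each $w$, fix one shortest path for every pair of vertices. Call these paths and their subpaths \emph{canonical}. There are at most $n^4$ of them.

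\begin{lemma}\label{lem:guide}
Consider a ball of radius $R\ge K$ in $\Omega$. There is a set of $\exp(O(R\ln^3n/K))$ metrics that contains a guide for every $w$ in the ball. Moreover, for each such $w$ there are edge masses, of total $O(R\ln n)$, such that the endpoints of a shortest path with $l$ edges and mass $x$ have link length at most $\min\{l,\,2x/K+1\}$.
\end{lemma}
\begin{proof}
We build the guide from the center of the ball and a short list of data about $w$. First list the at most $R/K$ edges whose weight differs from the center by more than $K$, with their weights. This gives a known vector $w^1$ such that $\delta=w-w^1$ has $\|\delta\|_\infty\le K$ and $\|\delta\|_1\le R$.

Set $\pi_e=1/|\E|$ for all $e$. While some pair has $d_w(u,v)>d_{w^1+2\pi}(u,v)+K$, list that pair and double $\pi$ on the lexicographically first shortest $u$--$v$ path $P$ for $w^1+2\pi$. This path has $\delta^+(P)>2\pi(P)+K$, where $\delta^+$ is the positive part. So the potential $\sum_e(\delta^+_e\ln\pi_e-\pi_e)$ increases by at least $(\pi(P)+K)/3$. The potential starts at $-2R\ln n-1$ or more, and never exceeds $R\ln K$. Hence there are $O(R\ln n/K)$ updates, and finally $\|\pi\|_1=O(R\ln n)$.

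Let $\rho_0=d_{w^1+2\pi}+K$, lowered to $w^1_e+K$ at the endpoints of an edge $e$ when that is smaller. Then $\rho_0\ge d_w$. Give $e$ the mass $\min\{K,2\pi_e+|\delta_e|\}$. At the endpoints of a shortest path that is a single edge or has mass below $K$, we have $\rho_0\le d_w+2K$. A shortest path of mass $x$ splits greedily into at most $2x/K+1$ such parts.

Let $A_0$ be a set of $O(R\ln^2n/\kappa)$ vertices meeting all canonical paths of mass at least $\kappa$. List the $O(R\ln^2n/K)$ edges of a $(2q-1)$-spanner of $(A_0,d_w)$, with their lengths. For $x\ne y$, let $\rho(x,y)$ be one plus the shortest path distance using $\rho_0$ and the spanner edges. The parts above are then links. The portion of a canonical path up to its first vertex in $A_0$ has mass at most $\kappa+K$, so its parts overestimate its length by at most $5\kappa$ in total. The same holds after its last vertex in $A_0$, and for a canonical path that misses $A_0$. Thus $\rho\le(2q-1)d_w+10\kappa+1$, and $\rho$ is a guide. Every listed item takes $O(\ln n)$ bits.
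\end{proof}

The next lemma is the core of the paper. It is proved in Section~\ref{sec:compress}.

\begin{lemma}[Compression]\label{lem:compress}
Let $\mathcal W$ be a subset of a ball of radius $R\ge1$ whose members have a common guide $\rho$. There is a random function $Z$ on $\mathcal W$ with two properties.
\begin{enumerate}[(a)]
\item The entropy of $Z(w)$ for uniform $w\in\mathcal W$, averaged over the choice of $Z$, is $O(R\ln n/K)$.
\item Fix $w\in\mathcal W$ and a pair $(u,v)$ of link length at most $h$. With probability at least $1/2$, every $w'\in\mathcal W$ with $Z(w')=Z(w)$ has $d_{w'}(u,v)\le d_w(u,v)+\sqrt h\,n^{O(c_0/q)}$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:main}
Fix $c_0\ge1$ and $\eta>0$. For every connected $n$-vertex graph, all weights $w\in[0,n^{c_0}]^{\E}$ and all $e^{-\sqrt{\ln n}}\le\epsilon\le1$, the algorithm above is $\epsilon$-DP and
\[
\Ex\max_{u,v}|d_{\hat w}(u,v)-d_w(u,v)|=O(n^{1/4+\eta}).
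\]
\end{theorem}
\begin{proof}
Let $h=\lceil K\sqrt n\rceil$, and let $\alpha\ge K$ be twice the error bound in Lemma~\ref{lem:compress}(b) for link length $h+1$. Thus $\alpha=n^{1/4+O(c_0/q)}$. We verify the hypothesis of Lemma~\ref{lem:mech} with diameter $2\alpha$. A ball of radius $R<K$ needs only one set. For $R\ge K$, take a maximal subset $\mathcal W_0$ of the ball whose members are pairwise more than $\alpha$ apart in $\err$. It suffices to prove $\ln|\mathcal W_0|\le\epsilon'R$.

For $w\in\mathcal W_0$, use the guide from Lemma~\ref{lem:guide}. Call a canonical path \emph{long} if its endpoints have link length above $h$. A long path has more than $h$ edges and mass at least $h$. So a smallest vertex set $A$ meeting all long paths has both $|A|=O(n\ln n/h)$ and $|A|=O(R\ln^2n/h)$. The set $A$ and all distances between its vertices, which are our shortcuts, can be listed with
\begin{equation}\label{eq:short}
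O(|A|^2\ln n)=O(Rn\ln^4n/h^2)=O(R/K)
\end{equation}
bits. Hence some $\mathcal W\subseteq\mathcal W_0$ with $\ln|\mathcal W|\ge\ln|\mathcal W_0|-O(R\ln^3n/K)$ has a common guide, a common set $A$, and common distances within $A$.

Take $\lceil3\log_2n\rceil$ independent functions from Lemma~\ref{lem:compress}. Call $w$ \emph{good} if, for each pair of link length at most $h+1$, one of these functions satisfies the conclusion of (b). Each $w$ is good with probability at least $1-1/n$. By Markov's inequality, we can fix the functions so that half of $\mathcal W$ is good and their joint entropy is $O(R\ln^2n/K)$.

Suppose that good vectors $w,w'$ agree under all the functions. A canonical path of $w$ that misses $A$ has link length at most $h$. Any other consists of a shortcut and two ends, each of link length at most $h+1$. Therefore $d_{w'}\le d_w+\alpha$. By symmetry $\err(w,w')\le\alpha$, so $w=w'$. The joint entropy is thus at least $\frac12\ln(|\mathcal W|/2)$. We conclude that $\ln|\mathcal W_0|=O(R\ln^3n/K)=O(\epsilon R/\ln n)$, which is at most $\epsilon'R$.

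Lemma~\ref{lem:mech} now gives error $n^{1/4+O(c_0/q)}$, and rounding adds at most one. Choose $q$ large in terms of $c_0$ and $\eta$.
\end{proof}

\head{Comments.} The algorithm does not depend on $\eta$, so its error is $n^{1/4+o(1)}$. For fixed $\epsilon$, the same bound holds with probability $1-n^{-10}$ if we split the budget among $O(\ln n)$ runs and take the median of each distance.

\subsection{A Matching Example}\label{sec:lower}

The lower bound is due to \citet{Bod}, building on \citet{BH}. We include a proof to confirm that small integer weights suffice. Like \citet{TE}, we argue by restricted invertibility.

\begin{lemma}\label{lem:lower}
There are $n$-vertex graphs on which every $(1,0.1)$-DP algorithm for integer weights at most $n^2$ needs error $\Omega(n^{1/4}/\ln n)$ to succeed with probability $0.9$.
\end{lemma}
\begin{proof}
Let $l=\lfloor\sqrt n/2\rfloor$ and let $\pi$ be a permutation of $\{1,\dots,l\}$. For $1\le i\le l$ and $y\in\mathbb Z_{l+1}$, join $a_{i,y}$ to $b_{i,y}$ with weight $4l^3+x_{i,y}$, where $x_{i,y}$ is a private bit. Join $b_{i,y}$ to $a_{i+1,y}$ with weight $4l^3$, and to $a_{i+1,y+1}$ with weight $4l^3+2l\pi(i)$. Add leaves to reach $n$ vertices. For $1\le s\le l$, the shortest path from $a_{1,y}$ to $a_{l+1,y+s}$ moves forward and rises exactly where $\pi(i)\le s$. Up to known constants, these $N=l(l+1)$ distances are $Ax$ for a fixed $N\times N$ incidence matrix $A$.

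We have $\tr A^\top A=Nl$. Also, $\tr((A^\top A)^2)$ is $l+1$ times the number of quadruples $(i,i',s,s')$ whose half-open rectangle contains no point $(j,\pi(j))$. For random $\pi$, a rectangle with sides $p,p'$ is empty with probability at most $e^{-pp'/l}$. So some $\pi$ gives $\tr((A^\top A)^2)=O(Nl^2\ln l)$. By Cauchy--Schwarz, $A^\top A$ has $k=\Omega(N/\ln l)$ eigenvalues that are at least $l/2$.

An orthogonal projection $\Pi$ of rank $k$ in $\mathbb R^N$ has $\lfloor k/4\rfloor$ coordinates such that $\|\Pi x\|^2\ge\frac{k}{4N}\|x\|^2$ for all $x$ supported on them \citep{SS}. Applying this to those eigenvectors gives $\|Ax\|^2=\Omega(l/\ln l)\|x\|^2$ on these coordinates. Put uniform bits there and zeros elsewhere. If the error is a small enough multiple of $\sqrt l/\ln l$, any consistent bit vector recovers $99\%$ of these bits. The expected fraction recovered is then at least $0.89$. Privacy bounds it by $(e+0.1)/(e+1)<0.76$.
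\end{proof}

\section{Compressing Distances of Small Link Length}\label{sec:compress}

This section proves Lemma~\ref{lem:compress}. Let $\Lambda=\lceil\ln\ln n\rceil^q$. Let $J$ be least with $\Gamma:=\Lambda^J\ge\ln^qn$, and let $I$ be least with $\Gamma^I\ge n^{c_0+1}$. Put
\[
F=\Gamma^3,\qquad\Theta=\Gamma^4,\qquad W=\Gamma^q,\qquad S=\Gamma^{q+4},\qquad M=\lceil e^{\ln^2n}\rceil.
\]
We will pass through $I$ distance scales, with ratio $\Gamma$ between consecutive scales. At each scale, a distance reduces to a shortest path problem on only $S$ nodes. We treat these small problems first.

\subsection{Small Networks}

Let $X=(X_a)_{a\in\mathcal C}$ be finitely many random variables with finite ranges and an arbitrary joint law. Fix nested partitions of $\mathcal C$ into \emph{blocks} of depth $0,1,\dots,J$. Depth $0$ consists of singletons, and depth $J$ of the single block $\mathcal C$.

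\begin{definition}[Network]
A network is a digraph with at most $S$ nodes, including a source and a sink. Each node has an \emph{owner} in $\mathcal C$. Each arc has a fixed length $\bar\ell$ and a private length $\ell\in[0,\bar\ell]$, where $\ell$ is a function of $X_a$ for the owner $a$ of the arc's tail.
\end{definition}

A \emph{discounted walk} $P$ carries an integer discount $0\le\gamma\le\bar\ell-\ell$ on each step, and $\cost(P)=\sum(\bar\ell-\gamma)$. It \emph{lies in} a block if the block owns the tails of all its steps. For a walk in a block of depth $j$ we define a norm. Let $\|P\|_0=\sum\gamma$, and
\begin{equation}\label{eq:norm}
\|P\|_j=\min\ \max\Bigg\{\bigg(\sum_{B'}\Big(\sum_{P_b\text{ in }B'}\|P_b\|_{j-1}\Big)^2\bigg)^{1/2},\ \ \frac1\Lambda\sum_b\|P_b\|_{j-1}\Bigg\}.
\end{equation}
The minimum is over splittings of $P$ into consecutive subwalks $P_b$, each lying in a block $B'$ of depth $j-1$. So discounts add within a block, and add in squares across blocks. The norm does not increase on passing to a subwalk, and a single step has norm $\gamma$.

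\begin{lemma}\label{lem:net}
There are $r=(\ln\ln n)^{O(q^3)}$ and $L_0=\Gamma^{O(1/q)}$ with the following property. For any family of at most $M$ networks, there is a function $U$ of $X$ with
\[
H(U)\le r\big(\TC(X)+1/M\big)
\]
that determines an estimate for each network. For every $X$ in the support, the estimate is at least the $\ell$-distance from source to sink. It is at most $\cost(P)+L_0\|P\|_J$ for every discounted source--sink walk $P$ with $\|P\|_J\le M$.
\end{lemma}
\begin{proof}
Put
\[
\Upsilon=\Lambda^{q^2},\quad N=\lceil4\Upsilon\ln S\rceil,\quad N_0=\lceil\ln M\rceil,\quad\lambda=13\sqrt{J\ln S},\quad\lambda'=4\lambda+3,\quad\Xi=18\Lambda^2,
\]
and let $k_1$ be least with $\Upsilon^{k_1}>S$. In each network, consider only the blocks that own a node. For such a block $B$, let $d_B$ be the distance that uses $\ell$ on arcs with tail owned by $B$, and $\bar\ell$ on the other arcs. It depends only on the variables in $B$.

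We construct directed distances $e_B$ that estimate $d_B$. At depth $0$, $e_B$ is the $\bar\ell$-distance. Phase $j=1,\dots,J$ treats depth $j$. For $B$ of depth $j$, write $B'$ for its sub-blocks of depth $j-1$, and $e_B^-$ for the shortest path closure of $\min_{B'}e_{B'}$. Ties are broken by fixed rules throughout.

\head{Tests.} A test consists of a block $B$ of depth $j$, nodes $u,v$ with $e^-_B(u,v)<\infty$, an integer $1\le k\le k_1$, and a power of two $T\in[1,M^2]$. Each network has at most $S^5$ tests over all phases.

The \emph{candidates} of the test are the $\Upsilon^k$ nodes $z$ owned by $B$ with least $e^-_B(u,z)+e^-_B(z,v)$, or all its nodes if there are fewer. For each $B'$ owning enough nodes, and all nodes $x,y$, form the \emph{list} of the $\Upsilon^{k-1}$ nodes $z$ owned by $B'$ with least $e_{B'}(x,z)+e_{B'}(z,y)$. There are at most $S^3$ lists. Choose a set $A$ of at most $N$ candidates that meets every list consisting of candidates.

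For $z,z'\in A$ owned by the same $B'$, the \emph{reading} of $(z,z')$ is the largest multiple of $T/N$ in $[0,T]$ not exceeding $(e^-_B(z,z')-d_{B'}(z,z'))^+$. All other pairs, and unreachable pairs, have reading zero. The \emph{value} $f$ of the test is the minimum of $\sum(e^-_B(z,z')-\gamma_{zz'})$ over simple $u$--$v$ paths on the node set $A\cup\{u,v\}$ and real numbers $\gamma_{zz'}$ on their steps. Here $\gamma_{zz'}$ lies between zero and the reading, and we require
\[
\sum_{B'}\Big(\sum_{z\text{ owned by }B'}\gamma_{zz'}\Big)^2\le T^2.
\]
If the variables of some sub-blocks change, we can set their $\gamma$'s to zero and keep the rest. So $f$ satisfies the hypothesis of Lemma~\ref{lem:tal}, with the sub-blocks as coordinates.

\head{The transcript.} Let $\nu_j$ be the product, over all blocks of depth $j-1$, of their marginal laws. Let $\mathcal R$ be the set of points that agree with all readings announced so far. Each such reading depends on one block of depth $j-1$, so $\nu_j(\cdot\mid\mathcal R)$ is still a product. A test \emph{fails} if its value at $X$ differs by more than $\lambda T$ from its median under this product.

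While some network has failing tests in $N_0$ distinct blocks of depth $j$, perform a \emph{round}: announce the network, $N_0$ such tests, and their readings. Each round strictly decreases $\nu_j(\mathcal R)$, so the phase ends. Then define $e_B$ by adding to $e^-_B$, for each test of $B$, an arc $(u,v)$ of length equal to the final median plus $\lambda T$, and taking the closure. Let $U$ be the sequence of all announcements.

\head{Entropy.} Let $\chi=12N_0\ln S$. A round has at most $MS^{5N_0}\le e^{\chi/2}$ choices of network and tests. Under $\nu_j(\cdot\mid\mathcal R)$, tests in distinct blocks are independent. So all tests of a fixed choice fail with probability at most $(4e^{-\lambda^2/4})^{N_0}\le e^{-(2J+1)\chi}$.

Let $n_j$ count the rounds of phase $j$, and $n_{<j}$ the earlier rounds. Run the first $j$ phases on a point drawn from $\nu_j$. This is well defined, since the support of $\nu_j$ lies in that of every earlier $\nu_{j'}$. Consider the sum of $\nu_j(\mathcal R)$ over transcripts with given counts. For each choice of tests, the possible readings partition $\mathcal R$. So an earlier round multiplies this sum by at most $e^{\chi/2}$, and a round of phase $j$ multiplies it by at most $e^{\chi/2-(2J+1)\chi}$. Consequently
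\[
\Ex_{\nu_j}\exp\big(\chi(2Jn_j-n_{<j})\big)\le(1-e^{-\chi/2})^{-2}.
\]
The relative entropy of the law of $X$ with respect to $\nu_j$ is at most $\TC(X)$. Apply \eqref{eq:dv} and sum over $j$. The total number $n_*$ of rounds, under the law of $X$, satisfies $\chi\Ex n_*\le\TC(X)+4e^{-\chi/2}$.

A round has at most $e^{\chi/2}(N+1)^{N_0N^2}$ outcomes. Give a transcript the weight $(e^{\chi}(N+1)^{N_0N^2})^{-n_*}$. These weights sum to at most $(1-e^{-\chi/2})^{-1}$, so
\[
H(U)\le\big(\chi+N_0N^2\ln(N+1)\big)\Ex n_*+2e^{-\chi/2}\le N^3\big(\TC(X)+1/M\big).
\]
We take $r=N^3$.

\head{Clean blocks.} Fix $X$ and a network. A block is \emph{clean} if no test in it, or in a block below it, fails at the end of its phase. By induction, $e_B\ge d_B$ for clean $B$, because every added arc has length at least $f\ge d_B(u,v)$.

The \emph{$e$-excess} of a discounted walk is the $e$-distance between its ends minus its cost. We claim the following.
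\begin{quote}
Let $P$ lie in a clean block $B$ of depth $j$. Let $\|P\|_j\le t\le M$, $0\le k\le k_1$ and $\beta=(\lambda')^j\Xi^kt$. Then either $P$ has $e_B$-excess at most $\beta$, or some subwalk $Q$, say from $x$ to $y$, has at least $\Upsilon^k$ \emph{witnesses}. These are nodes $z$ owned by $B$ with $e_B(x,z)+e_B(z,y)\le\cost(Q)+3\Lambda\beta$.
\end{quote}
We may take $t=\|P\|_j$. The first alternative holds if $j=0$ or $t=0$. Otherwise $t\ge1$. If $k=0$, the first node of $P$ is a witness for the subwalk consisting of that node. So let $j,k\ge1$, and suppose that the second alternative fails.

Take an optimal splitting in \eqref{eq:norm}, and put $\beta_b=(\lambda')^{j-1}\Xi^k\|P_b\|_{j-1}$. Then $\sum_b\beta_b\le\Lambda\beta/\lambda'$. A witness for a sub-block is also a witness for $B$. So by induction, every subwalk of $P_b$ has $e_{B'}$-excess at most $\beta_b$, where $B'$ contains $P_b$.

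Put $\varepsilon_b=3\Lambda\beta_b/\Xi$. Call a subwalk of $P_b$ \emph{wide} if it has $\Upsilon^{k-1}$ witnesses for $B'$ with slack $\varepsilon_b$. By induction at $k-1$, a subwalk containing no wide subwalk has excess at most $\varepsilon_b$. A single step does too. If $P_b$ has wide subwalks, let $[x,y]$ be one that ends earliest and $[x',y']$ one that starts latest. The portion before $x$, without its last step, contains no wide subwalk. So that portion has excess at most $2\varepsilon_b$, and likewise the portion after $y'$. If there is no wide subwalk, or if $x'$ precedes $y$, it follows that $P_b$ has excess at most $4\varepsilon_b$.

In the remaining case, consider the test $(B,u,v,k,T)$, where $u,v$ are the ends of $P$ and $T\in[\beta/\lambda',2\beta/\lambda')$. The list for $(B',x,y)$ consists of witnesses with slack $\varepsilon_b$. Each of its nodes $z$ has
\[
e^-_B(u,z)+e^-_B(z,v)\le\cost(P)+2\Lambda\beta/\lambda'+\varepsilon_b\le\cost(P)+3\Lambda\beta.
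\]
Fewer than $\Upsilon^k$ nodes of $B$ satisfy this bound, so the list consists of candidates. The same holds for $(B',x',y')$. Pick $z_b,z'_b\in A$ from these two lists. The number
\[
\ell_b=e_{B'}(z_b,y)+\cost[y,x']+e_{B'}(x',z'_b)
\]
satisfies $d_{B'}(z_b,z'_b)\le\ell_b$ and $e^-_B(z_b,z'_b)\le\ell_b+\beta_b$.

Go from $u$ to $v$ through all the pairs $z_b,z'_b$ in order, and discount the step $(z_b,z'_b)$ by $(e^-_B(z_b,z'_b)-\ell_b)^+\le\beta_b$. The resulting length is at most $\cost(P)+6\sum_b\varepsilon_b\le\cost(P)+\beta/\lambda'$. By \eqref{eq:norm}, the discounts meet the quadratic constraint of the test. Remove loops, and round the at most $N$ remaining discounts down to multiples of $T/N$. This shows $f\le\cost(P)+\beta/\lambda'+T$. The test does not fail, so $e_B(u,v)\le f+2\lambda T\le\cost(P)+\beta$. This proves the claim. At $k=k_1$ the second alternative is impossible, so the excess is always at most $(\lambda')^J\Xi^{k_1}\|P\|_j$.

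\head{The estimate.} The transcript need not reveal which blocks are clean, but at most $N_1=J^2N_0$ are not. For a set $\mathcal F$ of at most $N_1$ blocks of positive depth, take the source--sink distance in the closure of $\min_{B\notin\mathcal F}e_B$. Our estimate is the maximum of this distance over $\mathcal F$. Taking $\mathcal F$ to be the unclean blocks proves the lower bound.

For the upper bound, fix $\mathcal F$ and $P$. Split $P$ recursively by \eqref{eq:norm} as long as the current block is unclean or in $\mathcal F$. By the first term of \eqref{eq:norm}, the subwalks arising at any one block have total norm at most $\|P\|_J$. By the second term, the final subwalks have total norm at most $2N_1\Lambda\|P\|_J$. They lie in clean blocks outside $\mathcal F$. So we can take $L_0=2N_1\Lambda(\lambda')^J\Xi^{k_1}$. This is $\Gamma^{O(1/q)}$, since $N_1\le\Gamma^{3/q}$, $\lambda'\le\Lambda^{1/q}$ and $\Xi^{k_1}\le\Xi S^{3/q^2}$.
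\end{proof}

\head{Comments.} A union bound over all networks would need $\lambda^2\ge\ln n$. That would force $\Lambda$, and hence $r$, to be polylogarithmic in $n$, which is too large below. Tolerating a few unclean blocks avoids this.

\subsection{Routes and Clusters}

Fix $\mathcal W$ and $\rho$ as in Lemma~\ref{lem:compress}. From now on, balls in $\V$ refer to $\rho$. Put
\[
\Delta_i=\kappa\Gamma^i,\qquad\zeta=24cI\ln n\le\Gamma,\qquad\sigma_i=2\zeta\Delta_{i-1},\qquad s_{ij}=\Lambda^j\sigma_i,\qquad a_i=(1+1/I)^i\le3.
\]

\head{Boundary weights.} For $1\le i\le I$ and $1\le j<J$, independently draw a partition $\mathcal P_{ij}$ from Lemma~\ref{lem:ckr} at scale $s_{ij}$. Let $\pad_{ij}(x)$ be the distance from $x$ to the complement of its part (infinite if that is empty). A path near a boundary may cross it often, so we penalize such vertices by
\[
m_{ij}(x)=1+\frac{s_{ij}}{\sigma_i+\pad_{ij}(x)},\qquad m_i(x)=\prod_{1\le j<J}m_{ij}(x),\qquad\omega_i(x)=\prod_{i<i'\le I}m_{i'}(x).
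\]
Since $\pad_{ij}$ is $1$-Lipschitz, $m_{ij}(x)/m_{ij}(y)\le1+\rho(x,y)/\sigma_i$. Multiplying these bounds gives
\begin{equation}\label{eq:slow}
\omega_i(x)\le e^{3cJ/\zeta}\omega_i(y)\le2\omega_i(y)\qquad\text{whenever }\rho(x,y)\le3c\Delta_i.
\end{equation}
Summing Lemma~\ref{lem:ckr} over dyadic radii gives $\Ex m_{ij}(x)=O(1+\vartheta_{ij}\ln\Gamma)$, where $\vartheta_{ij}$ is the logarithm in that lemma. The scales are separated by factors of at least $8$, so $\sum\vartheta_{ij}\le\ln n$. Independence and the AM--GM inequality yield
\begin{equation}\label{eq:omega}
\Ex\omega_0(x)\le O(\ln\Gamma\ln\Lambda)^{IJ}\le\Lambda^{2IJ/q}=n^{O(c_0/q)}.
\end{equation}

\begin{definition}[Route]
A route is a sequence of consecutive hops $(x,y)\in\V^2$. A hop is either \emph{free}, with length $\rho(x,y)$ and size $0$, or \emph{paid}, with length $\max\{d_w(x,y),\rho(x,y)-\kappa\}$ and size $\lceil\omega_0(x)\rceil$. Let $D_w(u,v,t)$ be the least length of a $u$--$v$ route of total size at most $t$.
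\end{definition}

We have $d_w\le D_w\le\rho$. For a function $Y$ on $\mathcal W$, define the upper estimate
\[
D[Y](u,v,t)=\max\{D_{w'}(u,v,t):w'\in\mathcal W,\ Y(w')=Y(w)\}.
\]
It is determined by $Y(w)$ and lies between $D_w$ and $\rho$. It can only decrease when $Y$ is refined, and $D[Y](u,v,t+t')\le D[Y](u,z,t)+D[Y](z,v,t')$.

\head{Clusters.} At each level $0\le i\le I$ there is one cluster for each \emph{center} $z\in\V$, and the \emph{cores} of these clusters partition $\V$. At level $0$ the core is $\{z\}$. For $i\ge1$, draw independent exponential variables $\xi_z$ of mean $8cI\Delta_i$, and put $\phi(x)=\min_z(\rho(x,z)-\xi_z)$. Assign $x$ to the core of the minimizing center. A cluster of level $i-1$ with center $y$ is a \emph{child} of the level-$i$ cluster with center $z$ if
\[
\rho(y,z)-\xi_z\le\phi(y)+8c\Delta_i.
\]
Given the other shifts, this event is at most $e^{1/I}$ times as likely as the event that $z$ is the minimizer for $y$. So each cluster has at most $e^{1/I}$ parents in expectation.

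With probability at least $1-I/n^2$, all shifts at each level $i$ are at most $\zeta\Delta_i$. Call this event $\mathcal E$. On $\mathcal E$, every level-$i$ core lies within $\zeta\Delta_i$ of its center. When discussing level $i$, write $C(x)$ for the cluster of level $i-1$ whose core contains $x$. The triangle inequality gives, on $\mathcal E$:
\begin{equation}\label{eq:child}
\text{if $u$ is in the core of $C$ and $\rho(u,x)\le3c\Delta_i$, then $C(x)$ is a child of $C$.}
\end{equation}

\subsection{Nested Descriptions and Their Entropy}

Let $g^*=\lceil2r\ln K\rceil$, and let $k_0$ be least with $W^{k_0}>n$. For each cluster $C$ we define functions $Z^0_C,\dots,Z^{g^*}_C$ of $w\in\mathcal W$, each determined by the preceding one. At level $0$, $Z^0_C$ lists the weights of the edges at the center, and the others are constant.

Let $C$ have level $i\ge1$, and let $Y^g$ be the tuple of the $Z^g_{C'}$ over its children $C'$. Set $Z^0_C=Y^0$ and $Z^g_C=(Y^g,U^g)$ for $g\ge1$. (If $C$ has no children, all of these are constant.) To define $U^g$, condition a uniform $w\in\mathcal W$ on the value of $Y^g$, and apply Lemma~\ref{lem:net} to the following data.

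\begin{itemize}
\item \textbf{Variables and blocks.} The variables are the $Z^{g-1}_{C'}$. For $1\le j<J$, two children share a block of depth $j$ if their centers share a part of $\mathcal P_{ij'}$ for all $j\le j'<J$.

\item \textbf{Waypoint sets.} Write $\bar D=D[Y^g]$, which is fixed by the conditioning. Consider all $u,v\in\V$ and all integers $1\le t\le n\lceil\max\omega_0\rceil$ and $1\le k\le k_0$. The \emph{candidates} are the $W^k$ vertices $z$ with least $\bar D(u,z,4t)+\bar D(z,v,4t)$, or all vertices if there are fewer. Fix $6\Gamma n+1$ \emph{waypoint sets}, each of at most $\lceil W\ln(12\Gamma)\rceil$ candidates, with this property: given at most $6\Gamma$ sets, each of at least $W^{k-1}$ candidates, some waypoint set meets them all. Such a family exists. Indeed, a random waypoint set succeeds with probability at least $1/2$, and there are at most $2^{6\Gamma n}$ collections to consider.

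\item \textbf{Networks.} For each $(u,v,t,k)$ and each waypoint set $A$, the nodes are the pairs $(z,s)$ with $z\in A\cup\{u,v\}$ and $s\in\{0,\dots,\lfloor a_iF\rfloor\}$. The source is $(u,0)$ and the sink is $(v,\lfloor a_iF\rfloor)$. For $s\le s'$ there is an arc from $(z,s)$ to $(z',s')$, with \emph{budget} $t'=(s'-s)t/F$ and lengths
\[
\bar\ell=\bar D(z,z',t'),\qquad\ell=\min\big\{\bar\ell,\ D[Z^{g-1}_{C(z)}](z,z',t')\big\}.
\]
The owner of $(z,s)$ is $C(z)$. If $C(z)$ is not a child, use any owner and set $\ell=\bar\ell$.
\end{itemize}
Each network has at most $S$ nodes. Since $\omega_0\le\Gamma^{IJ}$, there are at most $M$ networks. The source--sink distance is at least $D_{w'}(u,v,a_it)$ for every $w'$ with the given value of $Y^g$. The estimate of Lemma~\ref{lem:net} depends only on $Z^g_C$, so every discounted source--sink walk $P^*$ of norm at most $M$ gives
\begin{equation}\label{eq:use}
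D[Z^g_C](u,v,a_it)\le\cost(P^*)+L_0\|P^*\|_J.
\end{equation}
Also, $Z^{g}_C$ is a function of $Y^{g-1}$, and hence of $Z^{g-1}_C$, as required.

\begin{lemma}\label{lem:entropy}
The tuple $Z$ of all $Z^{g^*}_C$ at level $I$ has expected entropy $O(R\ln n/K)$.
\end{lemma}
\begin{proof}
Let $\theta=1+1/r$, so that $K\le\theta^{g^*}\le3K^2$. Treat $U^0$ and everything with superscript $g^*+1$ as constant. Define
\[
\Psi(C)=\sum_{g=0}^{g^*}\theta^gH(Z^g_C\mid Z^{g+1}_C).
\]
For $C$ of positive level, put $x_g=\sum_{C'}H(Z^g_{C'}\mid Z^{g+1}_{C'})$, $y_g=H(Y^g\mid Y^{g+1})$ and $p_g=H(U^{g+1}\mid Y^{g+1})$. The average total correlation of $Y^g$ given $Y^{g+1}$ is at most $x_g-y_g$. So Lemma~\ref{lem:net} gives $p_g\le r(x_g-y_g+1/M)$. By nesting and the chain rule, $H(Z^g_C\mid Z^{g+1}_C)=y_g+p_{g-1}-p_g$. Therefore
\[
\Psi(C)=\sum_g\theta^g\Big(y_g+\frac{p_g}{r}\Big)\le\sum_g\theta^g\Big(x_g+\frac1M\Big)\le\sum_{C'}\Psi(C')+n^{-2}.
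\]
The descriptions at level $i-1$ do not depend on the shifts at level $i$. So from one level to the next, the expected sum of $\Psi$ grows by at most a factor $e^{1/I}$ and a term $1/n$.

At level $0$ the sum is at most $2\sum_eH(w_e)$. This is $O(R\ln n)$ by concavity of entropy, because at most $R$ weights differ from the center of the ball and each has $n^{O(1)}$ possible values. The expected sum at level $I$ is thus $O(R\ln n)$. Finally, $H(Z^{g^*}_C)\le\Psi(C)/K$.
\end{proof}

\subsection{Error Bound}

Fix $w\in\mathcal W$, assume $\mathcal E$, and write $D=D_w$. Put $L=26L_0\sqrt{\zeta(48c)^J}=\Gamma^{O(1/q)}$. As with small networks, we show that an estimate is accurate unless many vertices lie on nearly optimal routes.

\begin{lemma}\label{lem:acc}
Let $u$ be in the core of a cluster $C$ of level $i$. Let $t\ge0$ be an integer with $D(u,v,t)\le\Delta_i$. For $0\le g\le g^*$ and $0\le k\le k_0$, put
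\[
\beta=\Theta^{g+k}L^i\kappa\sqrt{t/\omega_i(u)}.
\]
Then at least one of the following holds.
\begin{enumerate}[(i)]
\item $D[Z^g_C](u,v,a_it)\le D(u,v,t)+\beta$.
\item At least $W^k$ vertices lie on $u$--$v$ routes of size at most $8a_it$ and length at most $D(u,v,t)+\Theta\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $i$. Let $P$ be an optimal route without repeated vertices. We may decrease $t$ to the size of $P$, since this strengthens both alternatives. If $k=0$, (ii) holds. If $t=0$ or $\beta\ge2c\Delta_i$, then (i) holds, because the estimate is at most $\rho(u,v)\le2c\Delta_i$. Otherwise $P$ has a paid hop, so $t\ge\omega_i(u)/2$ by \eqref{eq:slow}, and $\beta\ge\Theta L^i\kappa/2$. This settles $i=0$. We may now assume that $i,k\ge1$, that $\Theta\kappa\le\beta\le2c\Delta_i$, and that (ii) fails.

Suppose $g=0$. By \eqref{eq:child} and induction, $Z^0_C$ contains the weights of all edges at vertices within $3c\Delta_i$ of $u$. These include shortest paths in $G$ for all hops of $P$. So $P$ is no longer under any $w'$ with the same description, and (i) holds. Let $g\ge1$ from now on.

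\head{Step 1: subroutes are estimated well.} Let $P'$ be a $u$--$v$ route of size at most $(1+1/I)t$ and length at most $\len(P)+2\beta/\sqrt F$. Note that $2\beta/\sqrt F\le\Delta_{i-1}/2$. Let $Q$ be a subroute of $P'$ from $x$ to $y$, of size $t'$ and length at most $\Delta_{i-1}$. Then $\rho(u,x)\le3c\Delta_i$, so $C(x)$ is a child of $C$. By \eqref{eq:slow},
\[
\beta_Q:=\Theta^{g+k}L^{i-1}\kappa\sqrt{t'/\omega_{i-1}(x)}\ \le\ (\beta/L)\sqrt{2t'/t}.
\]
Alternative (ii) for $(x,y,t')$ at level $i-1$, with indices $(g,k)$ or $(g-1,k)$, would imply (ii) for $(u,v,t)$ by splicing the routes into $P'$. So induction gives
\begin{equation}\label{eq:sub}
\bar D(x,y,a_{i-1}t')\le\len(Q)+\beta_Q,\qquad D[Z^{g-1}_{C(x)}](x,y,a_{i-1}t')\le\len(Q)+\beta_Q/\Theta.
\end{equation}

\head{Step 2: choosing waypoints.} Cut $P$ greedily into maximal \emph{pieces} of length at most $\Delta_{i-1}/2$, with one separating hop between consecutive pieces. There are at most $3\Gamma$ pieces. Cut each piece in the same way into \emph{segments} of size at most $t/F$. Pieces and segments may be single vertices. In all there are at most $2F$ segments and $2F$ separating hops. Making a separating hop free costs at most $\kappa\le\beta/\Theta$.

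Apply the lemma at level $i-1$, with indices $(g,k-1)$, to each segment. Call the segment \emph{light} if (i) holds. Its estimate then exceeds its length by at most $\beta/\Theta$. Otherwise call it \emph{heavy}. A heavy segment has $W^{k-1}$ \emph{witnesses}. Each lies on a replacement for the segment that has size at most $24t/F$ and is longer by at most $\beta/\sqrt F$.

Splice in the replacement through one witness $z$. Apply \eqref{eq:sub} to its two halves and to all other segments, and make the separating hops free. This gives
\[
\bar D(u,z,4t)+\bar D(z,v,4t)\le\len(P)+(4F+2)\beta\le\len(P)+\Theta\beta.
\]
Since (ii) fails, fewer than $W^k$ vertices satisfy this bound. So every witness is a candidate for $(u,v,t,k)$. Hence one waypoint set $A$ contains, for each piece $b$ with a heavy segment, a witness $z_b$ of its first heavy segment and a witness $z'_b$ of its last. If these segments coincide, take $z'_b=z_b$.

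\head{Step 3: a discounted walk.} Splice in all these replacements. The size grows by at most $144\Gamma t/F\le t$, and the length by at most $6\Gamma\beta/\sqrt F$. The new route consists of four kinds of parts:
\begin{itemize}
\item the subroutes $Q_b$ from $z_b$ to $z'_b$, whose sizes we call $t_b$;
\item at most $6\Gamma$ halves of replacements, ending at $z_b$ or starting at $z'_b$;
\item light segments;
\item separating hops.
\end{itemize}
Step 1 applies to the first two kinds, by splicing within one piece at a time. Each half has $\beta_Q\le\beta/\sqrt F$.

In the network of $(u,v,t,k,A)$, walk from the source to the sink through the waypoints in order. Give each step $a_{i-1}$ times the size of its portion of the new route, rounded up to a multiple of $t/F$. These budgets total at most $a_{i-1}t+439\Gamma t/F\le(a_iF-1)t/F$. The last step takes the remainder. Discount the step from $z_b$ to $z'_b$ by
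\[
\gamma_b=\big\lfloor(\bar\ell-\len(Q_b)-\beta_{Q_b}/\Theta)^+\big\rfloor,
\]
and the other steps by zero. For a piece without such a step, put $\gamma_b=t_b=0$. By \eqref{eq:sub}, these discounts are allowed and $\gamma_b\le\beta_{Q_b}$. The resulting walk $P^*$ has
\begin{equation}\label{eq:cost}
\cost(P^*)\le\len(P)+12\Gamma\beta/\sqrt F+6F\beta/\Theta\le\len(P)+\beta/2.
\end{equation}
Let $p_b$ be the first vertex of piece $b$. Since $\rho(p_b,z_b)\le2c\Delta_{i-1}$, two uses of \eqref{eq:slow} give $\omega_{i-1}(z_b)\ge m_i(p_b)\omega_i(u)/4$. Hence
\begin{equation}\label{eq:sq}
\sum_b\gamma_b^2\,m_i(p_b)\le4(\beta/L)^2\sum_bt_b/t\le8(\beta/L)^2.
\end{equation}

\head{Step 4: the norm of the walk.} Let $x_b$ be the length of $P$ up to $p_b$, so that $x_{b+1}-x_b>\Delta_{i-1}/2$. An optimal route cannot be shortened by a free hop, and $\rho$ is a guide. Therefore
\begin{equation}\label{eq:taut}
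|x_b-x_{b'}|\le\rho(p_b,p_{b'})\le3c\,|x_b-x_{b'}|.
\end{equation}
Assign each step of $P^*$ to the piece of its tail. For a step of piece $b$, the center of its owner is within $2c\Delta_{i-1}+\zeta\Delta_{i-1}\le\sigma_i$ of $p_b$.

Write $s_j=\Lambda^j\sigma_i$ for $0\le j\le J$, and $m_{i0}=1$. A \emph{$j$-group} is a set $\mathcal G$ of consecutive pieces whose numbers $x_b$ differ by at most $s_j$ and whose steps lie in one block of depth $j$. We identify it with the walk formed by these steps. We show, for $1\le j\le J$, that
\begin{equation}\label{eq:group}
\|\mathcal G\|_j^2\le20\zeta(48c)^j\sum_{b\in\mathcal G}\gamma_b^2\prod_{j'<j}m_{ij'}(p_b).
\end{equation}
Let $0\le j<J$, and divide a $(j+1)$-group $\mathcal G$ from left to right. Each part $\mathcal H$ receives a number $y_{\mathcal H}\le s_j$. Suppose the next part starts with piece $b$.
\begin{itemize}
\item If $j=0$ or $\pad_{ij}(p_b)\le4\sigma_i$, the part is this piece alone, and $y_{\mathcal H}=\Delta_{i-1}/2$. Then $s_j/y_{\mathcal H}\le20\zeta m_{ij}(p_b)$. We split this part into single steps. At most one of them has nonzero norm, and we write $\|\mathcal H\|_j=\gamma_b$.
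\item Otherwise put $y_{\mathcal H}=\min\{s_j,\pad_{ij}(p_b)/(6c)\}$, and take all pieces $b'$ of $\mathcal G$ with $0\le x_{b'}-x_b\le y_{\mathcal H}$. By \eqref{eq:taut}, $\rho(p_b,p_{b'})\le\pad_{ij}(p_b)/2$. So the centers of all their owners lie in one part of $\mathcal P_{ij}$, and $\mathcal H$ is a $j$-group. Also $s_j/y_{\mathcal H}\le12c\,m_{ij}(p_{b'})$ for each $b'\in\mathcal H$.
\end{itemize}
The intervals $[x_b,x_b+y_{\mathcal H})$ are disjoint, and their lengths total at most $2\Lambda s_j$. Consider the parts with a discounted step in one given block of depth $j$. Their starting vertices are within $s_j+2\sigma_i\le3s_j$ of each other. By \eqref{eq:taut}, their numbers $y_{\mathcal H}$ total at most $4s_j$. Cauchy--Schwarz, applied to both terms of \eqref{eq:norm}, gives
\[
\|\mathcal G\|_{j+1}^2\le4\sum_{\mathcal H}\frac{s_j}{y_{\mathcal H}}\|\mathcal H\|_j^2.
\]
The two bounds on $s_j/y_{\mathcal H}$ now prove \eqref{eq:group} by induction on $j$.

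All the pieces together form a $J$-group. So \eqref{eq:sq} and \eqref{eq:group} give $\|P^*\|_J\le13\sqrt{\zeta(48c)^J}\,\beta/L=\beta/(2L_0)\le M$. Together with \eqref{eq:use} and \eqref{eq:cost}, this proves (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Take $Z$ from Lemma~\ref{lem:entropy}, which proves (a). For (b), use the at most $h$ links from $u$ to $v$ as paid hops. This route has length $d_w(u,v)\le\Delta_I$. By \eqref{eq:omega} and Markov's inequality, with probability at least $1/2$ the event $\mathcal E$ holds and the route has size $t\le h\,n^{O(c_0/q)}$. Apply Lemma~\ref{lem:acc} with $i=I$, $g=g^*$ and $k=k_0$. Alternative (ii) is impossible, since $W^{k_0}>n$. So every $w'$ with $Z(w')=Z(w)$ has
\[
d_{w'}(u,v)\le d_w(u,v)+\Theta^{g^*+k_0}L^I\kappa\sqrt t.
\]
Here $\Theta^{k_0}\le\Theta n^{4/q}$, $L^I=n^{O(c_0/q)}$ and $\kappa=n^{1/q+o(1)}$. Finally $g^*\ln\Theta\le\sqrt{\ln n}\,(\ln\ln n)^{O(q^3)}$, so $\Theta^{g^*}=n^{o(1)}$.
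\end{proof}

\section{Graph with Small Feedback Vertex Set}

The factor $n^{1/4}$ arose only from counting shortcuts in \eqref{eq:short}. A graph that is close to a forest needs fewer of them.

\begin{theorem}\label{thm:fvs}
In the setting of Theorem~\ref{thm:main}, suppose that deleting $\tau$ vertices of $G$ leaves a forest. Then the same algorithm has expected error $O((\tau+1)^{1/4}n^\eta)$.
\end{theorem}
\begin{proof}
We extend the list in the proof of Lemma~\ref{lem:guide}. Root each tree of the forest. Working upward, mark a vertex if some downward path from it through unmarked vertices has $\sum|\delta_e|\ge K$. These paths are edge-disjoint, so there are at most $R/K$ marks. List them with their forest distances to the root. Every vertex is joined to a marked ancestor, possibly itself, or to the root by a path with $\sum|\delta_e|\le2K$. So all distances to the root are known within $2K$, and all forest distances within $8K$. Add $8K$ to these estimates and include them in $\rho_0$.

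The endpoints of any shortest path inside the forest now form a link, since $16K+1\le\kappa$. A shortest path through $j$ deleted vertices therefore has link length at most $3j+1$. Repeat the proof of Theorem~\ref{thm:main} with $h=\lceil K\sqrt{\tau+1}\rceil$. A long path contains at least $h/3$ deleted vertices, so $|A|=O(\tau\ln n/h)$. The shortcuts again take $O(R/K)$ bits, and the error is $\sqrt h\,n^{O(c_0/q)}$.
\end{proof}

\head{Comments.} Attaching leaves to the $\tau$-vertex graph of Lemma~\ref{lem:lower} gives a lower bound of $\Omega(\tau^{1/4}/\ln\tau)$. So Theorem~\ref{thm:fvs} is tight up to a factor $n^{o(1)}$ for every $\tau$.

\section{Conclusion}

For polynomially bounded weights and single-edge adjacency, the optimal error of private APSP distance release on undirected graphs is $n^{1/4\pm o(1)}$, under both pure and approximate DP. This includes polynomially bounded integer weights in Sealfon's original model. In this setting, private routes cost no more in the exponent than public ones.

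We do not know whether this error can be reached in polynomial time. Our proof also does not cover weights of superpolynomial size, or real weights under $\ell_1$ adjacency, where one unit of change can be spread over polynomially many edges.

\begin{thebibliography}{99}\small
\bibitem[Alth\"ofer et~al.(1993)]{Alt} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput.\ Geom.}, 9, 1993.
\bibitem[Ashvinkumar et~al.(2025)]{Ash} V.~Ashvinkumar, A.~Bernstein, C.~Deng, J.~Gao, and N.~Wein. Low sensitivity hopsets. In \emph{ITCS}, 2025.
\bibitem[Austin(2018)]{Aus} T.~Austin. Measure concentration and the weak Pinsker property. \emph{Publ.\ Math.\ IH\'ES}, 128, 2018.
\bibitem[Bodwin and Hoppenworth(2023)]{BH} G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: confirming the $\sqrt n$ barrier. In \emph{FOCS}, 2023.
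\bibitem[Bodwin et~al.(2024)]{Bod} G.~Bodwin, C.~Deng, J.~Gao, G.~Hoppenworth, J.~Upadhyay, and C.~Wang. The discrepancy of shortest paths. In \emph{ICALP}, 2024. arXiv:2401.15781.
\bibitem[Calinescu et~al.(2001)]{CKR} G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. In \emph{SODA}, 2001.
\bibitem[Campbell(2024)]{Cam} J.~Campbell. A simple, nearly-optimal algorithm for differentially private all-pairs shortest distances. arXiv:2407.06913, 2024.
\bibitem[Chen et~al.(2023)]{Che} J.~Y.~Chen, B.~Ghazi, R.~Kumar, P.~Manurangsi, S.~Narayanan, J.~Nelson, and Y.~Xu. Differentially private all-pairs shortest path distances: improved algorithms and lower bounds. In \emph{SODA}, 2023.
\bibitem[Deng et~al.(2023)]{Den} C.~Deng, J.~Gao, J.~Upadhyay, and C.~Wang. Differentially private range query on shortest paths. In \emph{WADS}, 2023.
\bibitem[Dinitz et~al.(2025)]{Din} M.~Dinitz, C.~Fan, J.~Liu, J.~Upadhyay, and Z.~Zou. A generalized binary tree mechanism for differentially private approximation of all-pair distances. arXiv:2504.03354, 2025.
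\bibitem[Eldan(2018)]{Eld} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. arXiv:1811.11530, 2018.
\bibitem[Fan et~al.(2022)]{FLL} C.~Fan, P.~Li, and X.~Li. Breaking the linear error barrier in differentially private graph distance release. arXiv:2204.14247, 2022.
\bibitem[Fan et~al.(2026)]{FLZ} C.~Fan, J.~Liu, and Z.~Zou. A recursive edge decomposition framework for private distance estimation and beyond. arXiv:2612.16185, 2026.
\bibitem[Hardt and Rothblum(2010)]{HR} M.~Hardt and G.~N.~Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. In \emph{FOCS}, 2010.
\bibitem[Hardt and Talwar(2010)]{HT} M.~Hardt and K.~Talwar. On the geometry of differential privacy. In \emph{STOC}, 2010.
\bibitem[McSherry and Talwar(2007)]{MT} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.
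\bibitem[Mendel and Naor(2007)]{MN} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. \emph{J.\ Eur.\ Math.\ Soc.}, 9, 2007.
\bibitem[Miller et~al.(2013)]{MPX} G.~L.~Miller, R.~Peng, and S.~C.~Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.
\bibitem[Raghavendra and Tan(2012)]{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.
\bibitem[Sealfon(2016)]{Sea} A.~Sealfon. Shortest paths and distances with differential privacy. In \emph{PODS}, 2016.
\bibitem[Spielman and Srivastava(2012)]{SS} D.~A.~Spielman and N.~Srivastava. An elementary proof of the restricted invertibility theorem. \emph{Israel J.\ Math.}, 190, 2012.
\bibitem[Talagrand(1995)]{Tal} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ.\ Math.\ IH\'ES}, 81, 1995.
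\bibitem[Tofighi Mohammadi and Ebrahimi(2026)]{TE} A.~Tofighi Mohammadi and J.~B.~Ebrahimi. Differentially private all-pairs shortest path distances via two-sided recursion and multicommodity flow. arXiv:2612.43221, 2026.
\end{thebibliography}
\end{document}
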